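\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\RR{\mathbb{R}}
\def\ep{\varepsilon}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cI{\mathcal{I}}
\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\dd{\mathsf{d}}
\def\dom{\operatorname{dom}}
\def\re{\operatorname{Re}}

\begin{document}

\title{The gravothermal instability of star clusters\\ with a reflecting boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine exactly which isothermal spheres are linearly unstable under the gravitational Vlasov-Poisson-Landau system in a ball with specular reflection. For every positive collision strength, and with no symmetry imposed on the perturbations, a growing mode exists if and only if the density contrast exceeds Antonov's thermodynamic threshold, which is about 709. We count the growing modes and find their growth rates in the limit of weak collisions. Outside a discrete set of contrasts, we also show that nonlinear weak solutions of higher entropy leave the unstable spheres exponentially fast.
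\end{abstract}

\section{Introduction}

We study a cluster of stars that move in their common gravitational field and are slowly deflected by two-body encounters. The cluster is enclosed in the ball $B=\{|x|<R\}\subset\RR^3$. Its standard kinetic description \cite{BT} is the gravitational Vlasov-Poisson-Landau system (VPL)
\begin{equation}\label{VPL}
\partial_tf+v\cdot\nabla_xf-\nabla U_f\cdot\nabla_vf=\ep\,Q(f,f),\qquad
U_f=-\frac1{4\pi|x|}*\rho_f,\qquad \rho_f=1_B\int f\,dv,
\end{equation}
$$
Q(f,f)=\nabla_v\cdot\int\Phi(v-v_*)\big[f_*\nabla_vf-f(\nabla_vf)_*\big]dv_*,\qquad
\Phi(w)=\frac{|w|^2I-w\otimes w}{|w|^3}.
$$
Here $f(t,x,v)\ge0$ is the density of stars, a star subscript means evaluation at $v_*$, and $\ep>0$ measures the strength of the collisions. The gravitational constant is $1/4\pi$. At the wall we impose the specular condition
\begin{equation}\label{spec}
f(t,x,v)=f(t,x,v-2(v\cdot\omega)\omega),\qquad x=R\omega,\quad|\omega|=1 .
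\end{equation}
Formally the mass and the energy are conserved and the entropy does not decrease. The last two quantities are
$$
\cE[f]=\frac12\iint|v|^2f\,dvdx-\frac12\int_{\RR^3}|\nabla U_f|^2dx,\qquad
\cS[f]=-\iint f\ln f\,dvdx .
$$

Antonov \cite{An} discovered in 1962 that the Maxwellian equilibria in a ball cease to be local maxima of the entropy, at fixed mass and energy, once the central density exceeds about 709 times the density at the wall. Lynden-Bell and Wood \cite{LW} named the expected runaway the gravothermal catastrophe. It is the accepted explanation of core collapse in globular clusters. Antonov's statement, however, concerns a functional and not the evolution. {\em The problem solved in this paper is whether the kinetic equation itself becomes unstable at that threshold.}

Our method comes from the paper of Nguyen and Strauss \cite{NS} on collisionless plasmas with a reflecting wall, which builds on \cite{Lin,LS}. There the particle density of a mode $e^{\lambda t}$ is eliminated, leaving a self-adjoint operator $\cL^\lambda$ on the potentials. This operator is followed from $\lambda=\infty$ to $\lambda=0$, where it involves the projection onto the invariants of the particle motion. We show that the scheme survives the addition of collisions. The invariants then shrink to a finite-dimensional space, and $\cL^0$ turns into Antonov's second variation of the entropy.

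\subsection{Equilibria}

Let $\psi(r)$, with $r=|x|$, be the solution of Emden's equation
$$
\psi''+\frac2r\psi'=e^{-\psi},\qquad\psi(0)=\psi'(0)=0 .
$$
It is a smooth function of $x$ and increases with $r$. Put
$$
\rho_0=e^{-\psi},\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad E=\tfrac12|v|^2+\psi,\qquad M=\rho_0\mu=(2\pi)^{-3/2}e^{-E}.
$$
In $B$ the potential $U_0=U_M$ differs from $\psi$ by a constant, so $M$ is a steady solution of \eqref{VPL}, \eqref{spec}. It is called the {\em isothermal sphere}. Every nonrotating spherical Maxwellian equilibrium takes this form after a rescaling of $t,x,v,f$, which alters the equation only through $\ep$. Thus the family has the single parameter $R$, and the density contrast is $e^{\psi(R)}$. We denote the mass of $M$ by $m$ and its dimensionless energy by
$$
\Theta(R)=4\pi R\,\cE[M]/m^2 .
$$

\subsection{Spaces and operators}

Let $\cH=L^2(B\times\RR^3;M\,dvdx)$, with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Let $X=\dot H^1(\RR^3)$, with norm $\|\nabla\phi\|_{L^2}$. Restriction to $B$ is a compact map $j:X\to\cH$. Its adjoint is $j^*g=-U_{Mg}$, and we put $\cK=jj^*$. We usually write $\phi$ for $j\phi$. A function is {\em radial} if it is invariant under simultaneous rotations of $x$ and $v$.

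With $w=v-v_*$ and $\sigma=\Phi*\mu$, define
$$
\dd=|w|^{-3/2}\,w\times(\nabla_v-\nabla_{v_*}),\qquad
c(g,h)=\frac12\iiint MM_*\,\dd(g+g_*)\cdot\overline{\dd(h+h_*)}\,dv_*dvdx,
$$
$$
\|g\|_\cV^2=\|g\|^2+\iint M\,\sigma\nabla_vg\cdot\overline{\nabla_vg}\,dvdx .
$$
Let $\cV\subset\cH\subset\cV'$ be the space with this norm and its antidual, and let $L:\cV\to\cV'$ be the operator of the form $c$. Let $\cC$ be the space of smooth, compactly supported functions on $\overline B\times\RR^3$ that satisfy \eqref{spec}. The transport operator is $D=v\cdot\nabla_x-\nabla\psi\cdot\nabla_v$. As in \cite{NS}, we build the boundary condition into its domain. We say that $u\in\cW$ if $u\in\cV$ and
$$
\langle Du,\zeta\rangle:=-(u,D\zeta),\qquad\zeta\in\cC,
$$
extends to an element of $\cV'$. Finally we set
$$
A=D+\ep L,\qquad\dom A=\{u\in\cW:Du+\ep Lu\in\cH\}.
$$

Substituting $f=M(1+g)$ in \eqref{VPL} and dropping the quadratic terms gives $\partial_tg+D(g-\cK g)+\ep Lg=0$. Since $L$ annihilates functions of $x$, the linearized system is
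\begin{equation}\label{lin}
\partial_tg=\cG g,\qquad\cG=-A(1-\cK).
\end{equation}
A {\em growing mode} is a nonzero $g\in\dom A$ with $\cG g=\lambda g$ and $\re\lambda>0$.

Let $\cP$ be the orthogonal projection of $\cH$ onto the span of $1$ and $E$. Then $\cH_0=\ker\cP$ consists of the perturbations that preserve mass and energy. The key operator is $\cL^0=1-j^*(1-\cP)j$ on $X$, that is,
\begin{equation}\label{L0}
(\cL^0\phi,\phi)_X=\int_{\RR^3}|\nabla\phi|^2dx-\|(1-\cP)\phi\|^2 .
\end{equation}
It is a compact perturbation of the identity and does not depend on $\ep$. We denote by $n$ the number of its negative eigenvalues, counted with multiplicity.

\subsection{Main results}

The first theorem is a sharp criterion. No symmetry of the perturbations is assumed.

\begin{theorem}\label{thm1}
Let $R>0$ and $\ep>0$.

(i) If $\cL^0\ge0$, then \eqref{lin} has no growing mode. If $\cL^0>0$, every solution with data in $\cH_0$ is bounded in $\cH$ for $t\ge0$.

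(ii) The spectrum of $\cG$ in $\{\re\lambda>0\}$ consists of real, semisimple eigenvalues.

(iii) Counted with multiplicity, there are exactly $n$ of them, $\lambda_1\ge\dots\ge\lambda_n>0$.
\end{theorem}

The second theorem evaluates the criterion and identifies the time scale.

\begin{theorem}\label{thm2}
The critical points of $\Theta$ form a sequence $R_1<R_2<\cdots$ tending to infinity.

(i) We have $n=\#\{k:R_k<R\}$, and $\cL^0$ has a kernel exactly when $R$ is one of the $R_k$. All growing modes are radial. In particular, for every $\ep>0$, the isothermal sphere has a growing mode if and only if $R>R_1$.

(ii) For fixed $R>R_1$ and $1\le i\le n$, the ratio $\lambda_i/\ep$ tends to a limit $\Lambda_i\in(0,\infty)$ as $\ep\to0$. The $\Lambda_i$ are growth rates of the orbit-averaged equation \eqref{avg}.
\end{theorem}

The radius $R_1$ is Antonov's threshold. The known numerical values, which the proofs do not use, are $R_1\approx34.4$, $e^{\psi(R_1)}\approx709$ and $\Theta(R_1)\approx-0.335$.

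The third theorem concerns the nonlinear system. Weak solutions are defined in subsection \ref{ss-weak}.

\begin{theorem}\label{thm3}
Let $\ep>0$ and $R>R_1$, with $R$ not one of the $R_k$, and let $0<\lambda<\lambda_n$. There are $\delta_0,C>0$ with the following property. Let $f$ be a weak solution of VPL on $[0,T_*]$ that has the mass and energy of $M$, with $\cS[f(0)]\ge\cS[M]$ and $f(0)\ne M$. If $\|\rho_f(t)-\rho_0\|_{L^2(B)}\le\delta_0$ for all $t\le T_*$, then
$$
T_*\le C+\frac1\lambda\ln\frac1{\|f(0)-M\|_{L^1}} .
$$
There exist such initial data with $f(0)/M-1\in\cC$ arbitrarily small in any $C^k$ norm.
\end{theorem}

Theorem \ref{thm3} is an a priori statement about every weak solution, for as long as it exists. We do not construct nonlinear solutions, and we do not describe the collapse that is expected after they leave the equilibrium.

The thermodynamic side of the problem is classical. After \cite{An,LW}, Katz \cite{Katz} counted the directions of increasing entropy by a turning point argument, and Padmanabhan \cite{Pad} found the marginal perturbation explicitly. The formula for $n$ is theirs; we include a proof because we need the exact index and nullity. The dynamics has been studied in gas and fluid models \cite{HS,SB} and in Fokker-Planck models, usually averaged over orbits following H\'enon \cite{He}. See in particular Inagaki \cite{In}, Ipser and Kandrup \cite{IK}, and the simulations of Cohn \cite{Co}. These works support the picture proved here by formal arguments and numerical computation. We know of no earlier proof that an isothermal sphere is unstable under the kinetic equation.

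The rigorous theory of VPL that we know of treats the repulsive case near a uniform Maxwellian, which is stable \cite{Guo12,DGO}. For collisionless galaxies, the method of \cite{Lin} was used by Guo and Lin \cite{GL}; see \cite{Rein} for a survey. The closest collisional result is that of Esposito, Guo and Marra \cite{EGM}. They proved the instability of a homogeneous Maxwellian in a Vlasov-Boltzmann mixture, starting from a growing mode of the collisionless equation. That route is closed here, because the collisionless operator is positive for every $R$ (Lemmas \ref{nonradial} and \ref{DFB}). The gravothermal instability is created by the collisions. In finite dimensions such behavior is described by the Kelvin-Tait-Chetaev theorem; see \cite{MO}.

Section 2 establishes the properties of $A$. The delicate point is that the weak specular condition produces no boundary flux, and this is proved in the appendix. In Section 3 the dissipation of entropy bounds the number of growing modes from above. In Section 4 we construct that many real modes by continuation. There is no integral formula along trajectories as in \cite{NS}, but velocity reversal still makes $\cL^\lambda$ self-adjoint. The reality of all the growing modes follows because the two counts agree. Theorem \ref{thm2} is proved in Section 5. Theorem \ref{thm3} is proved in Section 6, using the compactness method of Bardos, Golse and Levermore \cite{BGL}.

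\section{The linearized system}

\subsection{The collision and transport operators}

We use the following standard facts on the linearized Landau operator \cite{DL,Guo02}. They apply at each $x$, and $\rho_0$ is bounded above and below in $B$. The matrix $\sigma(v)$ is smooth, with eigenvalues between positive multiples of $(1+|v|)^{-3}$ and $(1+|v|)^{-1}$. The expression $c(g,g)+\|g\|^2$ is equivalent to $\|g\|_\cV^2$. Moreover $c(g,g)=0$ if and only if
\begin{equation}\label{inv}
g=\alpha(x)+b(x)\cdot v+\beta(x)|v|^2 .
\end{equation}

\begin{lemma}\label{dense}
The space $\cC$ is dense in $\cW$ for the norm $\|u\|_\cV+\|Du\|_{\cV'}$. Consequently
\begin{equation}\label{skew}
\langle Du,\zeta\rangle=-\overline{\langle D\zeta,u\rangle}\qquad\text{for all }u,\zeta\in\cW .
\end{equation}
\end{lemma}

The density is proved in the appendix. For $u,\zeta\in\cC$, identity \eqref{skew} is the divergence theorem, since $DM=0$ and the boundary integrand is odd in $v\cdot\omega$. Let $Jg(x,v)=g(x,-v)$.

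\begin{lemma}\label{lemA}
The operator $A$ is m-accretive on $\cH$, with $\re(Au,u)=\ep c(u,u)$ and $A^*=JAJ$. Each $\phi\in H^1(B)$ belongs to $\dom A$, with $A\phi=v\cdot\nabla\phi$. Furthermore
$$
\ker A=\ker A^*=\operatorname{span}\{1,\ E,\ (x\times v)_1,\ (x\times v)_2,\ (x\times v)_3\}.
$$
\end{lemma}

\begin{proof}
The formula for $\re(Au,u)$ follows from \eqref{skew}. Let $\lambda>0$ and $h\in\cH$. The form
$$
\lambda(u,\zeta)-(u,D\zeta)+\ep c(u,\zeta)
$$
is continuous in $u\in\cV$ for each $\zeta\in\cC$. For $u=\zeta$ its real part is at least a positive multiple of $\|\zeta\|_\cV^2$. By Lions' version of the Lax-Milgram lemma \cite{Li}, there is $u\in\cV$ for which the form equals $(h,\zeta)$ for all $\zeta\in\cC$. Then $u\in\dom A$ and $(\lambda+A)u=h$. So $A$ is m-accretive.

The map $J$ preserves $\cC$ and $c$ and anticommutes with $D$. Hence $JAJ$ acts as $-D+\ep L$, and \eqref{skew} gives $JAJ\subset A^*$. Both operators are m-accretive, so they coincide. The assertion about $\phi$ follows from the divergence theorem.

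For a function of the form \eqref{inv} we have, in the sense of distributions,
\begin{equation}\label{poly}
Dg=|v|^2v\cdot\nabla\beta+v_iv_k\partial_ib_k+v\cdot(\nabla\alpha-2\beta\nabla\psi)-b\cdot\nabla\psi .
\end{equation}
If $Ag=0$, then $c(g,g)=0$ and \eqref{poly} vanishes. Thus $\beta$ and $\alpha-2\beta\psi$ are constant, and $b$ is a rigid motion tangent to the spheres, hence a rotation. Conversely the five listed functions are specular and are annihilated by $D$ and $L$. Their span is invariant under $J$.
\end{proof}

\subsection{Growing modes}

Since $\cK$ maps $\cH$ boundedly into $H^2(B)$, the operator $A\cK=v\cdot\nabla\cK$ is compact. So $\cG$, with domain $\dom A$, is a compact perturbation of $-A$. It generates a strongly continuous semigroup, and its spectrum in $\{\re\lambda>0\}$ consists of isolated eigenvalues of finite algebraic multiplicity.

\begin{lemma}\label{collide}
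Every growing mode satisfies $c(g,g)>0$.
\end{lemma}

\begin{proof}
Otherwise $g$ has the form \eqref{inv} and $\lambda g+D(g-\cK g)=0$. By \eqref{poly},
$$
\nabla\beta=0,\qquad\partial_ib_k+\partial_kb_i=-2\lambda\beta\delta_{ik},\qquad
\lambda b=-\nabla(\alpha-\cK g-2\beta\psi),\qquad\lambda\alpha=b\cdot\nabla\psi .
$$
The first three equations give $b=b_0-\lambda\beta x$ with a constant vector $b_0$. Now $g$ is smooth, so the weak specular condition means that $b\cdot x=0$ on $\partial B$. Hence $b=0$ and $\beta=0$. The last equation then gives $\alpha=0$, a contradiction.
\end{proof}

\section{Linear stability}

\subsection{Invariants and dissipation}

The second variation of the free energy $\cE-\cS$ at $M$ is the form
$$
\cI(g)=((1-\cK)g,g)=\|g\|^2-\|j^*g\|_X^2 .
$$

\begin{lemma}\label{lemI}
(i) The restriction of $\cI$ to $\cH_0$ has index $n$ and the same nullity as $\cL^0$. It is coercive if $\cL^0>0$.

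(ii) For a solution of \eqref{lin} with data in $\dom A$, the projection $\cP g$ is constant and
$$
\frac d{dt}\cI(g)=-2\ep\,c(g,g).
$$
\end{lemma}

\begin{proof}
Put $T=(1-\cP)j$. On $\cH_0$ the form $\cI$ is represented by $1-TT^*$, while $\cL^0=1-T^*T$. The compact operators $TT^*$ and $T^*T$ have the same nonzero eigenvalues, with multiplicity. This proves (i).

By Lemma \ref{lemA} the range of $A$ lies in $\cH_0$, so $\cP g$ is constant. With $u=(1-\cK)g$ we have $\frac d{dt}\cI(g)=-2\re(Au,u)=-2\ep c(u,u)$, and $c(u,u)=c(g,g)$.
\end{proof}

\subsection{Proof of stability}

Let $Z$ be the sum of the generalized eigenspaces of $\cG$ with $\re\lambda>0$.

\begin{lemma}\label{upper}
We have $Z\subset\cH_0$, and $\cI$ is negative definite on $Z$. Hence $\dim Z\le n$.
\end{lemma}

\begin{proof}
Each $g\in Z$ lies in a finite-dimensional invariant subspace on which $\cG$ has its spectrum in $\{\re\lambda>0\}$. So $g$ is in the range of $\cG$, hence in $\cH_0$. The solution $g(t)$ with $g(0)=g$ exists for all $t$ and tends to zero as $t\to-\infty$. By Lemma \ref{lemI},
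$$
\cI(g)=-2\ep\int_{-\infty}^0c(g(t),g(t))\,dt .
$$
Suppose that $g\neq0$ and this integral vanishes. Then the span of $\{g(t):t\le0\}$ consists of functions of the form \eqref{inv}. This span is finite-dimensional and invariant under $\cG$, so it contains a growing mode. That contradicts Lemma \ref{collide}.
\end{proof}

Theorem \ref{thm1}(i) follows from Lemmas \ref{lemI} and \ref{upper}. The bound on solutions extends from $\dom A\cap\cH_0$ to $\cH_0$ by density.

\section{Linear instability}

\subsection{Operators}

For $\lambda>0$ we define the contraction $\cQ_\lambda$ on $\cH$ and the operator $\cL^\lambda$ on $X$ by
$$
\cQ_\lambda=\lambda(\lambda+A)^{-1},\qquad\cL^\lambda=1-j^*(1-\cQ_\lambda)j .
$$

\begin{lemma}\label{lemL}
(i) $\cL^\lambda$ is self-adjoint and is a compact perturbation of the identity.

(ii) The map $\lambda\mapsto\cL^\lambda$ is norm continuous on $[0,\infty)$, with the value \eqref{L0} at $\lambda=0$. It tends to the identity as $\lambda\to\infty$.

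(iii) The map $\phi\mapsto(1-\cQ_\lambda)\phi$ is injective from $\ker\cL^\lambda$ into $\ker(\cG-\lambda)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemA}, $\cQ_\lambda^*=J\cQ_\lambda J$. Since $Jj=j$ and $j$ is compact, (i) follows.

Continuity for $\lambda>0$ comes from the resolvent identity. As $\lambda\to\infty$, $\cQ_\lambda\to1$ strongly. To treat $\lambda\to0$, note that $\cQ_\lambda=1$ on $\ker A$, while
$$
\|\cQ_\lambda Au\|=\lambda\|(1-\cQ_\lambda)u\|\le2\lambda\|u\|,\qquad u\in\dom A .
$$
The range of $A$ is dense in $(\ker A^*)^\perp=(\ker A)^\perp$. So $\cQ_\lambda$ converges strongly to the orthogonal projection onto $\ker A$. On functions of $x$ this projection agrees with $\cP$, because $x\times v$ is odd in $v$. Composition with the compact map $j$ turns both strong limits into norm limits. This proves (ii).

Let $\cL^\lambda\phi=0$ and $g=(1-\cQ_\lambda)\phi$. Then $j^*g=\phi$, which proves injectivity. Also $(1-\cK)g=-\cQ_\lambda\phi$, so that $\cG g=A\cQ_\lambda\phi=\lambda g$.
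\end{proof}

\subsection{Construction of the growing modes}\label{ss-constr}

Let $\kappa_1(\lambda)\le\kappa_2(\lambda)\le\cdots$ be the min-max values of $\cL^\lambda$. Those below $1$ are eigenvalues. By Lemma \ref{lemL}, each $\kappa_i$ is continuous on $[0,\infty)$ and tends to $1$ at infinity. For $i\le n$ we have $\kappa_i(0)<0$, so we may choose $\lambda_i>0$ with $\kappa_i(\lambda_i)=0$.

If $k$ of the chosen numbers coincide, the corresponding $\cL^\lambda$ has a kernel of dimension at least $k$. Lemma \ref{lemL}(iii) therefore produces $n$ linearly independent growing modes, with the real eigenvalues $\lambda_1,\dots,\lambda_n$. By Lemma \ref{upper} they span $Z$. This completes the proof of Theorem \ref{thm1}. It also shows that any such choice of zeros lists the whole unstable spectrum.

\section{Isothermal spheres}

In this section we prove Theorem \ref{thm2}. All our operators commute with rotations, so they respect the decomposition into spherical harmonics.

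\subsection{Nonradial perturbations}

\begin{lemma}\label{nonradial}
If $\phi\in X\setminus\{0\}$ has mean zero on every sphere $\{|x|=r\}$, then
$$
\int_{\RR^3}|\nabla\phi|^2dx>\int_B\rho_0|\phi|^2dx=\|\phi\|^2 .
$$
\end{lemma}

\begin{proof}
Differentiating $\Delta U_0=\rho_01_B$ shows that the positive function $h=U_0'$ satisfies
$$
-r^{-2}(r^2h')'+2r^{-2}h-\rho_01_{\{r<R\}}h=\rho_0(R)\,\delta_{r=R}.
$$
Multiply by $r^2|\varphi|^2/h$, where $\varphi\in C_c^\infty(0,\infty)$, and integrate. We get
$$
\int_0^\infty\big(r^2|\varphi'|^2+2|\varphi|^2\big)dr-\int_0^Rr^2\rho_0|\varphi|^2dr
=\int_0^\infty r^2h^2\Big|\Big(\frac\varphi h\Big)'\Big|^2dr+\frac{R^2\rho_0(R)}{h(R)}|\varphi(R)|^2 .
$$
By density and Fatou's lemma, the left side is at least the right side whenever $\varphi$ is the coefficient of a spherical harmonic of degree $l\ge1$ in $\phi$. The right side vanishes only for $\varphi=0$. Since $l(l+1)\ge2$, the lemma follows.
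\end{proof}

Thus the negative and null spaces of $\cL^0$ are radial. Repeating subsection \ref{ss-constr} in the radial subspace gives $n$ radial growing modes. Hence every growing mode is radial.

\subsection{Radial perturbations}

Put $p=r^2\rho_0$, $q=r\psi'$ and $y=p/q$, and let a dot denote $r\,d/dr$. Emden's equation becomes
\begin{equation}\label{milne}
\dot p=p(2-q),\qquad\dot q=p-q=q(y-1),\qquad\dot y=y(3-q-y),
\end{equation}
with $q\to0$ and $y\to3$ as $r\to0$. The function $p-2\ln p+\frac12(q-2)^2$ has derivative $-(q-2)^2$. So $(p,q)$ tends to the rest point $(2,2)$ without reaching it. This point is a focus, with exponents $(-1\pm i\sqrt7)/2$. Hence the zeros of $\dot q$ form a sequence $r_1<r_2<\cdots$ tending to infinity. We put $r_0=0$.

Outside integrals, $p$, $q$ and $y$ are now evaluated at $R$. One checks by differentiation that $\int_0^Rq^2dr=R(6q-2p-q^2)$. Also $m=4\pi Rq$, and $U_0'=Rq/r^2$ outside $B$. It follows that
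\begin{equation}\label{theta}
\Theta=\frac{p-\frac32q}{q^2},\qquad\dot\Theta=-\frac{yY}q,\qquad\text{where}\quad Y=q-\frac{11}2+2y+\frac3{2y}.
\end{equation}
The function $z=2-q$ is the regular radial solution of $\Delta z+\rho_0z=0$, and
\begin{equation}\label{ints}
\int_B|\nabla\psi|^2=4\pi R(6q-2p-q^2),\qquad\int_B\nabla z\cdot\nabla\psi=-4\pi R(q^2-3q+p).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
{\it Step 1: reduction to the ball.} The variance of $|v|^2/2$ under $\mu$ is $3/2$. So for radial $\phi$,
$$
(\cL^0\phi,\phi)_X=\max_{\alpha,\beta\in\mathbb C}\Big\{\int_{\RR^3}|\nabla\phi|^2-\int_B\rho_0|\phi-\alpha-\beta\psi|^2-\tfrac32m|\beta|^2\Big\}.
$$
The form in braces is negative definite in $(\alpha,\beta)$. As a form in $(\phi,\alpha,\beta)$ it therefore has index $n+2$ and the same nullity as $\cL^0$. Take as new variables $\beta$, the function $\chi=\phi-\alpha-\beta\psi$ in $B$, and the restriction of $\phi$ to the exterior of $B$. The exterior part decouples and is positive definite. So the form
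$$
\mathcal B(\chi,\beta)=\int_B\big(|\nabla\chi+\beta\nabla\psi|^2-\rho_0|\chi|^2\big)-\tfrac32m|\beta|^2,\qquad\chi\in H^1(B)\text{ radial},
$$
has index $n+2$ and the same nullity as $\cL^0$.

{\it Step 2: the index of $\mathcal B$.} The form $\mathcal B(\cdot,0)$ belongs to the radial Neumann problem for $-\Delta-\rho_0$. The critical points of $z$ are the $r_k$. By Sturm's oscillation theorem, this form has index $k+1$ for $r_k<R\le r_{k+1}$. It is degenerate only for $R=r_{k+1}$, and its kernel is then spanned by $z$.

Let $r_k<R<r_{k+1}$. The critical point of $\mathcal B(\cdot,1)$ solves $-\Delta\chi-\rho_0\chi=\rho_0$ with $\chi'(R)=-\psi'(R)$. Thus $\chi=-1+z/(y-1)$, where $y=y(R)$. By \eqref{ints} the critical value is
$$
s(R)=\int_B|\nabla\psi|^2-\tfrac32m+\frac1{y-1}\int_B\nabla z\cdot\nabla\psi=-\frac{4\pi R\,pY}{y-1}.
$$
Hence $n=k$ if $s<0$ and $n=k-1$ if $s\ge0$. There is a kernel exactly when $s=0$.

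If $R=r_{k+1}$, then $\int_B\nabla z\cdot\nabla\psi=4\pi Rqz\ne0$. After the nondegenerate part of $\mathcal B(\cdot,0)$ is eliminated, a $2\times2$ form remains, with a zero diagonal entry and a nonzero off-diagonal entry. It has one sign of each kind. So $n=k$ and there is no kernel.

{\it Step 3: the sign of $s$.} At $R=r_k$, $k\ge1$, we have $y=1$, $Y=-z\neq0$ and $\dot y=z$. Therefore $s\to-\infty$ as $R\uparrow r_k$, and $s\to+\infty$ as $R\downarrow r_k$. In particular the zeros of $s$ are exactly the critical points of $\Theta$. At such a point $q=\frac{11}2-2y-\frac3{2y}$, and \eqref{milne} gives $\dot y=(y-1)(y-\frac32)$. Hence
$$
\dot Y=(y-1)\Big[q+\Big(2-\frac3{2y^2}\Big)\Big(y-\frac32\Big)\Big]=(y-1)\Big[\frac32+\Big(1-\frac3{2y}\Big)^2\Big].
$$
So $\dot s<0$ at every zero of $s$. For small $R$ we have $Y\approx1$ and $s<0$. We conclude that $s<0$ on $(0,r_1)$, and that for each $k\ge1$ the function $s$ has exactly one zero $R_k$ in $(r_k,r_{k+1})$, where it passes from positive to negative. Together with Step 2, this proves the assertion.
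\end{proof}

\subsection{Weak collisions}

In this subsection all functions are radial. Let $\cV_0=\{u\in\cW:Du=0\}$, a closed subspace of $\cV$. It contains the smooth, compactly supported functions of $E$ and $|x\times v|^2$. Let $\cP_0$ be the orthogonal projection onto the closure of $\cV_0$ in $\cH$. On this closure, the restriction of $c$ to $\cV_0$ defines a self-adjoint operator $\bar L\ge0$, the orbit-averaged collision operator. By Lemma \ref{lemA} its kernel is spanned by $1$ and $E$. In the slow time $\tau=\ep t$, the linearized orbit-averaged equation is
\begin{equation}\label{avg}
\partial_\tau\cP_0g=-\bar L(1-\cK)g,\qquad(1-\cK)g\in\dom\bar L .
\end{equation}

The next lemma expresses stability in the absence of collisions. It is the inequality of Doremus, Feix and Baumann \cite{DFB}. We adapt the proof of Kandrup and Sygnet \cite{KS} to the wall.

\begin{lemma}\label{DFB}
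For all $R$ and all radial $\phi\in X$, we have $\|(1-\cP_0)\phi\|^2\le\frac34\|\phi\|_X^2$.
\end{lemma}

\begin{proof}
We may take $\phi$ smooth and real. Since $r^3\psi'$ increases, almost every value of $(E,|x\times v|^2)$ determines one periodic radial motion. It consists of an outgoing arc, from the pericentre to the apocentre or the wall, and the same arc reversed. On radial functions $dvdx$ is a constant multiple of $dt\,dE\,d|x\times v|^2$.

Let $\bar\phi$ be the time average of $\phi$ over the motion. It is a function of $E$ and $|x\times v|^2$, so $\|(1-\cP_0)\phi\|\le\|\phi-\bar\phi\|$. On each arc define $\chi$ by $d\chi/dt=\phi-\bar\phi$, with $\chi=0$ at both ends.

The function $h=x\cdot v$ has no zero inside the arc, and
$$
\frac{d^2h}{dt^2}=-\Big(\rho_0+\frac{\psi'}r\Big)h .
$$
Jacobi's inequality therefore gives $\int(d\chi/dt)^2dt\ge\int(\rho_0+\psi'/r)\chi^2dt$. Since $\rho_0$ decreases, $\psi'/r\ge\rho_0/3$. Hence $\iint M\rho_0\chi^2\le\frac34\|\phi-\bar\phi\|^2$. Integrating by parts along the arcs, we obtain
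$$
\|\phi-\bar\phi\|^2=\iint M\phi\frac{d\chi}{dt}=-\iint M\chi\,v\cdot\nabla\phi
\le\Big(\iint M\rho_0\chi^2\Big)^{1/2}\|\nabla\phi\|_{L^2(B)} .
$$
The last two inequalities prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
For $\Lambda>0$ put
$$
\bar\cQ_\Lambda=\Lambda(\Lambda+\bar L)^{-1}\cP_0,\qquad\bar\cL^\Lambda=1-j^*(1-\bar\cQ_\Lambda)j .
$$
If $\bar\cL^\Lambda\phi=0$, then $e^{\Lambda\tau}(1-\bar\cQ_\Lambda)\phi$ solves \eqref{avg}.

By the spectral theorem, $\bar\cL^\Lambda$ is nondecreasing in $\Lambda$. It tends in norm to $\cL^0$ as $\Lambda\to0$. As $\Lambda\to\infty$ it tends to $1-j^*(1-\cP_0)j$, which is at least $\frac14$ by Lemma \ref{DFB}. By the analytic Fredholm theorem it has a kernel only for isolated $\Lambda$. So for $i\le n$ its $i$th min-max value has a single zero $\Lambda_i\in(0,\infty)$, and changes sign there.

Fix $\Lambda$ and $\phi$. The function $u_\ep=\cQ_{\ep\Lambda}\phi$ solves
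$$
\Lambda u_\ep+\ep^{-1}Du_\ep+Lu_\ep=\Lambda\phi .
$$
By \eqref{skew} it is bounded in $\cV$, and so $Du_\ep\to0$ in $\cV'$. Any weak limit $u$ thus lies in $\cV_0$. Testing with $\zeta\in\cV_0$ removes the transport term, again by \eqref{skew}, and gives $\Lambda(u,\zeta)+c(u,\zeta)=\Lambda(\phi,\zeta)$. Hence $u=\bar\cQ_\Lambda\phi$.

Since $j$ and $j^*$ are compact, $\cL^{\ep\Lambda}\to\bar\cL^\Lambda$ in norm as $\ep\to0$. For any $\eta>0$ and small $\ep$, the zero $\lambda_i$ in subsection \ref{ss-constr} can therefore be chosen with $|\lambda_i/\ep-\Lambda_i|<\eta$. These zeros list the whole unstable spectrum.
\end{proof}

\section{Nonlinear instability}

\subsection{Weak solutions}\label{ss-weak}

We use the formulation of Villani \cite{Vi}. A {\em weak solution} on $[0,T_*]$ is a function $f\ge0$, weakly continuous in time with values in $L^1$, with the following properties.
\begin{itemize}
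\item[(a)] The function $(1+|v|^2+|\ln f|)f$ is integrable at each time, $\rho_f$ is bounded in $L^2(B)$, and the mass and the energy are constant.
\item[(b)] The distribution $\Xi=\dd\sqrt{ff_*}$ on $\{v\ne v_*\}$ is square integrable, and for each $t$
$$
\cS[f(t)]\ge\cS[f(0)]+2\ep\int_0^t\|\Xi\|_{L^2}^2\,dt' .
$$
\item[(c)] For every $\zeta\in\cC$, in the sense of distributions in time,
$$
\frac d{dt}\iint f\zeta=\iint f\,(v\cdot\nabla_x\zeta-\nabla U_f\cdot\nabla_v\zeta)-\ep\iiint\sqrt{ff_*}\ \Xi\cdot\dd(\zeta+\zeta_*).
$$
\end{itemize}
The last integral makes sense because $\dd(\zeta+\zeta_*)$ is bounded and $\|\sqrt{ff_*}\|_{L^2}=\|\rho_f\|_{L^2}$. Smooth solutions with rapid decay in $v$ satisfy these conditions.

Let $f$ have the mass of $M$, and put
$$
a=\|U_f-U_0\|_X,\qquad H=\iint f\ln(f/M)\ge0 .
$$
Then $\cE[f]-\cE[M]=\iint(f-M)E-\frac12a^2$. If $f$ also has the energy of $M$, it follows that
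\begin{equation}\label{free}
\iint(f-M)E=\tfrac12a^2,\qquad\cS[f]-\cS[M]=\tfrac12a^2-H .
\end{equation}
We call a weak solution {\em admissible} if it has the mass and energy of $M$ and $\cS[f(0)]\ge\cS[M]$. For such a solution, (b) and \eqref{free} give
\begin{equation}\label{bounds}
H(t)+2\ep\int_0^t\|\Xi\|_{L^2}^2\,dt'\le\tfrac12a(t)^2 .
\end{equation}
The function $a(t)$ is continuous, because $\rho_f$ is weakly continuous in $L^2(B)$.

\subsection{The unstable cone}

From now on $R$ is as in Theorem \ref{thm3}, so that $n\ge1$ and $\cL^0$ is invertible. Let $g_1,\dots,g_n$ be a real basis of $Z$ with $\cG g_i=\lambda_ig_i$. Put
$$
u_i=(1-\cK)g_i,\qquad\pi_i(g)=(g,Ju_i),\qquad\pi=(\pi_1,\dots,\pi_n).
$$

\begin{lemma}\label{cone}
On the cone $\{g\in\cH_0:\cI(g)\le0\}$, the quantities $|\pi(g)|$ and $\|j^*g\|_X$ are comparable.
\end{lemma}

\begin{proof}
The map $J$ preserves $\cH_0$ and $\cI$. By Lemma \ref{upper}, $JZ$ is a negative definite subspace of $\cH_0$ of the maximal dimension $n$. Its orthogonal complement in $\cH_0$ with respect to $\cI$ is $\{\pi=0\}$. Since $\cI$ is nondegenerate on $\cH_0$, it is positive on this complement. It is coercive there because $\cK$ is compact.

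Write $g=g'+g''$ with $g'\in JZ$ and $\pi(g'')=0$. If $\cI(g)\le0$, then $\cI(g'')\le-\cI(g')$. So $\|g\|\le C\|g'\|\le C'|\pi(g)|$. The opposite bound $|\pi(g)|\le C\|g\|$ is clear. Finally $\|g\|\le\|j^*g\|_X\le C\|g\|$ on the cone.
\end{proof}

\subsection{The linearized limit}

\begin{lemma}\label{growth}
Let $0<\lambda<\lambda_n$. There are $T,\delta_0>0$ with the following property. If an admissible solution satisfies $\|\rho_f-\rho_0\|_{L^2(B)}\le\delta_0$ on $[t_0,t_0+T]$, then $a(t_0+T)\ge e^{\lambda T}a(t_0)$.
\end{lemma}

\begin{proof}
The time $T$ will be fixed in Step 5 and depends only on $\lambda$, $\lambda_n$ and the constants in Lemma \ref{cone}. Suppose that no $\delta_0$ works. After translations in time we have solutions $f_k$ on $[0,T]$ such that $\rho_{f_k}\to\rho_0$ in $L^2(B)$ uniformly in $t$, and
\begin{equation}\label{contra}
a_k(T)<e^{\lambda T}a_k(0).
\end{equation}
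Put $\eta_k=\max_{[0,T]}a_k$, so that $0<\eta_k\to0$. By \eqref{bounds}, $H_k(t)\le\frac12a_k(t)^2$, and $\Xi_k/\eta_k$ is bounded in $L^2$. Define $\gamma_k$ by $\sqrt{f_k}=\sqrt M(1+\frac12\eta_k\gamma_k)$. Then
\begin{equation}\label{expand}
\eta_k^{-1}(f_k-M)=M\gamma_k+\tfrac14\eta_kM\gamma_k^2 .
\end{equation}
The function $h(z)=z\ln z-z+1$ satisfies $h(z)\ge(\sqrt z-1)^2$, and $H_k=\iint Mh(f_k/M)$. Hence $\|\gamma_k(t)\|^2\le2$.

{\it Step 1: compactness.} For $\zeta\in\cC$, condition (c) reads
\begin{equation}\label{weakk}
\begin{aligned}
\frac d{dt}\iint(f_k-M)\zeta={}&\iint(f_k-M)D\zeta-\iint f_k\nabla(U_{f_k}-U_0)\cdot\nabla_v\zeta\\
&-\ep\iiint\sqrt{f_kf_{k*}}\ \Xi_k\cdot\dd(\zeta+\zeta_*).
\end{aligned}
\end{equation}
The right side is $O(\eta_k)$ in $L^2(0,T)$. By \eqref{expand} and the Arzel\`a-Ascoli theorem, a subsequence of $\gamma_k(t)$ converges weakly in $\cH$, uniformly in $t$, to a weakly continuous $\gamma(t)$. Next,
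$$
|\rho_{f_k}-\rho_0|\le\big\|\sqrt{f_k}-\sqrt M\big\|_{L^2_v}\big(\sqrt{\rho_{f_k}}+\sqrt{\rho_0}\big).
$$
So $(\rho_{f_k}-\rho_0)/\eta_k$ is bounded in $L^{4/3}(B)$. Since $X$ embeds compactly in $L^4(B)$, we obtain
\begin{equation}\label{field}
\eta_k^{-1}(U_{f_k}-U_0)\to-j^*\gamma\quad\text{in }C([0,T];X).
\end{equation}
In particular $\max_{[0,T]}\|j^*\gamma\|_X=1$.

{\it Step 2: the limit lies in the cone.} Conservation of mass and \eqref{expand} give $(\gamma(t),1)=0$. For the energy we claim that
\begin{equation}\label{tail}
\iint ME\,(\sqrt{z}-1)^2=O(\eta_k^{3/2}),\qquad z=f_k/M .
\end{equation}
Where $z>e^{E/2}$, we have $E(\sqrt z-1)^2\le2(\sqrt z-1)^2\ln z\le Ch(z)$. This region contributes $O(\eta_k^2)$. By H\"older's inequality the remaining region contributes at most $H_k^{3/4}(\iint ME^4e^{E/2})^{1/4}$. This proves \eqref{tail}. Now \eqref{free} and \eqref{expand} give $(\gamma(t),E)=0$.

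For bounded real $\zeta$, use the inequality $h(z)\ge(z-1)\xi-(e^\xi-1-\xi)$ with $\xi=\eta_k\zeta$. It yields
$$
(\gamma(t),\zeta)-\tfrac12\|\zeta\|^2\le\liminf\eta_k^{-2}H_k(t)\le\tfrac12\|j^*\gamma(t)\|_X^2 .
$$
Taking the supremum over $\zeta$, we find $\cI(\gamma(t))\le0$ for every $t$.

{\it Step 3: regularity of the limit.} We may assume that $\Xi_k/\eta_k$ converges weakly in $L^2$ to some $\Xi_\infty$. We have $\dd(MM_*)=0$ and
$$
\sqrt{f_kf_{k*}}=\sqrt{MM_*}\Big(1+\tfrac12\eta_k(\gamma_k+\gamma_{k*})+\tfrac14\eta_k^2\gamma_k\gamma_{k*}\Big),
$$
where $\gamma_k\gamma_{k*}$ is bounded in $L^1_{loc}$. Hence $\Xi_\infty=\frac12\sqrt{MM_*}\,\dd(\gamma+\gamma_*)$ as distributions on $\{v\neq v_*\}$.

Let $\tilde\Phi=\vartheta(|w|)\Phi$, where $\vartheta$ is a smooth cutoff with values in $[0,1]$, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. The matrix $\tilde\sigma=\tilde\Phi*\mu$ is comparable to $\sigma$. As distributions,
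$$
\tilde\sigma\nabla_v\gamma=-\int\mu_*\vartheta\,|w|^{-3/2}w\times\dd(\gamma+\gamma_*)\,dv_*+\tilde\Phi*(\mu\nabla_v\gamma).
$$
By the Cauchy-Schwarz inequality, the first term $\Psi$ on the right satisfies
$$
\Psi\cdot\tilde\sigma^{-1}\Psi\le\int\mu_*|\dd(\gamma+\gamma_*)|^2dv_* .
$$
After an integration by parts, the second term is bounded pointwise by $C\|\gamma\|_{L^2(\mu\,dv)}$. Since $\tilde\sigma^{-1}$ grows at most like $|v|^3$, we conclude that $\gamma\in L^2(0,T;\cV)$.

{\it Step 4: the limit equation.} We have $\sqrt{f_kf_{k*}}\to\sqrt{MM_*}$ strongly in $L^2$. Indeed the norms converge because $\rho_{f_k}\to\rho_0$ in $L^2$. The inner products with $\sqrt{MM_*}$ converge because $\int\sqrt{f_kM}\,dv\to\rho_0$ in $L^2$. Also $\int f_k\nabla_v\zeta\,dv$ is bounded in $L^2(B)$ and converges in $L^1(B)$ to $\int M\nabla_v\zeta\,dv$.

Using these facts and \eqref{field}, we divide \eqref{weakk} by $\eta_k$ and pass to the limit. With $u=(1-\cK)\gamma\in L^2(0,T;\cV)$, the result is
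$$
\frac d{dt}(\gamma,\zeta)=\langle D\zeta-\ep L\zeta,u\rangle\qquad\text{for real }\zeta\in\cC .
$$
By Lemma \ref{dense} this extends to real $\zeta\in\cW$. Choose $\zeta=Ju_i$. Then $(D-\ep L)\zeta=-JAu_i=\lambda_iJg_i$, and therefore
$$
\frac d{dt}\pi_i(\gamma)=\lambda_i((1-\cK)\gamma,Jg_i)=\lambda_i\pi_i(\gamma).
$$

{\it Step 5: conclusion.} By Steps 1 and 2 and Lemma \ref{cone}, $\pi(\gamma)$ is not identically zero. By Step 4 it never vanishes, and $|\pi(\gamma(T))|\ge e^{\lambda_nT}|\pi(\gamma(0))|$. Lemma \ref{cone} now gives
$$
\|j^*\gamma(T)\|_X\ge c_1e^{\lambda_nT}\|j^*\gamma(0)\|_X>0,
$$
with $c_1>0$ independent of $T$. Fix $T$ so that $c_1e^{\lambda_nT}>e^{\lambda T}$. This contradicts \eqref{contra} and \eqref{field}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

Let $f$ be as in the theorem. For each integer $k\ge0$ with $kT\le T_*$, Lemma \ref{growth} gives
$$
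e^{\lambda kT}a(0)\le a(kT)\le C\delta_0 .
$$
By \eqref{bounds} and the Csisz\'ar-Kullback-Pinsker inequality, $a(0)^2\ge2H(0)\ge m^{-1}\|f(0)-M\|_{L^1}^2$. The bound on $T_*$ follows.

It remains to produce the data. Since $n\ge1$, by density there is a real $g\in\cC\cap\cH_0$ with $\cI(g)<0$. Choose a real $h=h(|v|)\in\cC$ with $\int\mu h\,dv=0$ and $(h,E)=1$. For small $s\neq0$ put
$$
f(0)=M\Big(1+sg+\tfrac12s^2\|j^*g\|_X^2\,h\Big).
$$
This function is positive and has the mass of $M$. It also has the energy of $M$, because $\iint(f(0)-M)E=\frac12s^2\|j^*g\|_X^2=\frac12a^2$. By \eqref{free},
$$
\cS[f(0)]-\cS[M]=-\tfrac12s^2\cI(g)+O(s^3)>0 .
$$
This completes the proof. \qed

\appendix
\section{The specular condition}

Here we prove the density statement of Lemma \ref{dense}. Results of this type go back to Baouendi and Grisvard \cite{BG}. Extension by reflection across a specular wall was used for the Landau equation in \cite{GHJO}.

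Let $u\in\cW$, and let $\vartheta$ be a smooth, compactly supported cutoff equal to $1$ near zero. Multiplication by $\vartheta(E/k)$ preserves $\cC$ and commutes with $D$. As $k\to\infty$ it converges strongly to the identity in $\cV$ and in $\cV'$. So we may assume that $u$ has bounded support in $v$.

On such functions the norms of $\cV$ and $\cV'$ are equivalent to those of $L^2_xH^1_v$ and $L^2_xH^{-1}_v$, and $\nabla\psi\cdot\nabla_vu\in L^2$. Replacing $\zeta$ by $\zeta/M$ in the definition of $\cW$, we find $G\in L^2_xH^{-1}_v$ such that
\begin{equation}\label{app1}
-\iint u\,v\cdot\nabla_x\zeta\,dvdx=\langle G,\zeta\rangle\qquad\text{for all }\zeta\in\cC .
\end{equation}
It suffices to find $u_k\in\cC$, with supports in a fixed bounded set, such that $u_k\to u$ in $L^2_xH^1_v$ and $v\cdot\nabla_xu_k\to G$ in $L^2_xH^{-1}_v$.

Split $u$ by a radial partition of unity. For the piece supported away from the wall, mollify first in $x$, which commutes with $v\cdot\nabla_x$, and then in $v$. So we may assume that $u$ is supported in $\{r\ge R/2\}$.

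Rotations of $(x,v)$ preserve $\cC$ and commute with $v\cdot\nabla_x$. We average $u$ against a smooth approximate identity on $SO(3)$. We may then assume that all derivatives of $u$ along the generators $\Gamma=x\times\nabla_x+v\times\nabla_v$ lie in $L^2_xH^1_v$. In particular $x\times\nabla_xu\in L^2$. With $x=r\omega$ we have
$$
v\cdot\nabla_x=(v\cdot\omega)\partial_r+r^{-2}(x\times v)\cdot(x\times\nabla_x).
$$
The second term can be integrated by parts on each sphere. Therefore \eqref{app1} gives
\begin{equation}\label{app2}
-\iiint u\,(v\cdot\omega)\partial_r\zeta\,dr\,d\omega\,dv=\langle G_1,\zeta\rangle\qquad\text{for all }\zeta\in\cC,
\end{equation}
with some $G_1\in L^2_xH^{-1}_v$.

Extend $u$ and $G_1$ to $r>R$ so that they are invariant under the reflection
$$
S(r,\omega,v)=(2R-r,\ \omega,\ v-2(v\cdot\omega)\omega).
$$
This map commutes with $(v\cdot\omega)\partial_r$ and with $\Gamma$. If $\zeta$ is any test function in $\{0<r<2R\}$, the restriction of $\zeta+\zeta\circ S$ to $\{r\le R\}$ belongs to $\cC$. So \eqref{app2} implies that $(v\cdot\omega)\partial_ru=G_1$ in the sense of distributions across $r=R$.

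Now mollify in $r$ with an even kernel. The result $u_\delta$ is invariant under $S$, hence specular at $r=R$. As $\delta\to0$,
$$
u_\delta\to u\ \text{ in }L^2_xH^1_v,\qquad\Gamma u_\delta\to\Gamma u\ \text{ in }L^2,\qquad(v\cdot\omega)\partial_ru_\delta\to G_1\ \text{ in }L^2_xH^{-1}_v .
$$
Therefore $v\cdot\nabla_xu_\delta\to G$ in $L^2_xH^{-1}_v$ on $B\times\RR^3$.

Each $u_\delta$ belongs to $H^1$ in all variables. Finally we mollify it in $v$ with a radial kernel. This operation preserves the specular condition and converges in $H^1$. The resulting functions are smooth in $r$, in $v$ and along $\Gamma$, so they belong to $\cC$. \qed

\end{document}
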